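\documentclass[10pt,paper=a4,headings=small]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\setkomafont{sectioning}{\rmfamily\bfseries}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\Sel}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\begin{document}
\title{\large Vertical progressions of zeros in the Selberg class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for $d>99/19$ every vertical arithmetic progression in the strip $\frac{2}{d+1}<\Re(s)<\frac{d-1}{d+1}$ consists of zeros of some function of degree $d$ in the Selberg class. No progression outside the closure of this strip does. Under the expected distribution of primes in short intervals the same holds for all $d>3$, whereas for $d<3$ there are no progressions of zeros at all.
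\end{abstract}

\section{Introduction}
By a theorem of Putnam \cite{Pu}, the zeros of the Riemann zeta function contain no infinite progression $\frac12+ik\tau$, $k=1,2,\dots$. Lapidus and van Frankenhuijsen \cite[Ch.\,11]{LvF} gave a second proof and extended it to further Dirichlet series. Quantitative versions are due to Martin and Ng \cite{MN} and to Li and Radziwi\l\l\ \cite{LR}.

For $L$-functions of large degree no such theorem is known. The question matters because the poles of an Euler factor lie in vertical progressions. If an entire $L$-function has an Euler factor with a pole, then the product of the other factors vanishes along a progression. Luo, Rudnick and Sarnak \cite{LRS} use zeros forced by local poles to bound non-temperedness. R\"osner and Weissauer \cite{RW} use a whole progression of such zeros to deduce genericity from a non-vanishing hypothesis. One would therefore like to know whether Euler product, functional equation and Ramanujan bound exclude progressions of zeros. We show that they do not, and we determine how much they do exclude.

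In precise terms, let $F$ have degree $d>0$ in the Selberg class $\Sel$, let $\tau>0$, and suppose that $F(s_0+ik\tau)=0$ for all large integers $k$. We prove that then
\begin{equation}\label{eq:strip}
\frac{2}{d+1}\le\Re(s_0)\le\frac{d-1}{d+1}\,.
\end{equation}
Our main result is the converse (Thm.\,\ref{thm:exist}). If $d>99/19$, if $\tau>0$ is arbitrary and if both inequalities are strict, then some entire $F\in\Sel$ of degree $d$ vanishes at $s_0+ik\tau$ for every $k\in\IZ$. This applies in particular to every progression on the critical line. The number $99/19$ comes only from what is known about the following statement, where $0<\vartheta<1$.

\begin{hypothesis}\label{hyp}
For all large $x$, the interval $[x,x+x^\vartheta]$ contains $\gg x^\vartheta/\log x$ primes.
\end{hypothesis}

Baker, Harman and Pintz \cite{BHP} proved this for $\vartheta=0.525$. It follows from the Riemann hypothesis for $\vartheta>\frac12$, and it is expected for every $\vartheta>0$. Our construction works for $d>1+2/(1-\vartheta)$. So the expected statement gives all $d>3$, which is optimal by \eqref{eq:strip}. We do not decide the two boundary lines in \eqref{eq:strip}, and for $3<d\le 99/19$ the existence remains conditional. Our examples also leave the question open for automorphic $L$-functions.

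The proof of \eqref{eq:strip} is a first moment computation of the kind found in \cite{LR}, with the unbalanced lengths of \cite{LRS}. The new part is the construction. It uses the mechanism of \cite{LRS}, \cite{RW} in the opposite direction: we prescribe a factor with poles on the progression and solve the functional equation for the values at the primes. Zeros have been prescribed through the values at primes for Helson zeta functions \cite{Seip}, \cite{BR}, but there no functional equation is imposed. The reason that there is enough freedom is a density effect, like the one behind the Fourier non-uniqueness sets of Kulikov, Nazarov and Sodin \cite{KNS}.

We remark that the examples also show that Landau's exponent $\frac{d-1}{d+1}$ for sums of coefficients is optimal in $\Sel$, and that they are incompatible with several standard conjectures on this class. See Section~\ref{sec:cons}.

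\section{Preliminaries}
We write $f^*(s)=\overline{f(\bar s)}$. The Selberg class $\Sel$ (see \cite{Sel}, \cite{KP}) consists of the series $F(s)=\sum a(n)n^{-s}$ with $a(1)=1$ and the following properties.
\begin{enumerate}
\item[i)] $a(n)\ll_\epsilon n^\epsilon$ for every $\epsilon>0$.
\item[ii)] $(s-1)^lF(s)$ is entire of finite order for some integer $l\ge0$.
\item[iii)] $\Phi(s)=Q^s\prod_j\Gamma(\lambda_js+\mu_j)F(s)$ satisfies $\Phi(s)=w\,\Phi^*(1-s)$, where $Q>0$, $\lambda_j>0$, $\Re(\mu_j)\ge0$ and $|w|=1$.
\item[iv)] $\log F$ is a Dirichlet series supported on prime powers, with coefficients $O(n^\theta)$ for some $\theta<\frac12$.
\end{enumerate}
The degree is $d=2\sum\lambda_j$. The Euler factor $F_p(s)=\sum_ka(p^k)p^{-ks}$ converges absolutely for $\Re(s)>0$ and has no zero with $\Re(s)\ge\frac12$. The function $F$ grows polynomially in vertical strips, and its zeros of large height are symmetric under $s\mapsto1-\bar s$. Write iii) as $F(s)=\Delta(s)F^*(1-s)$. For fixed $\sigma$ and $t\to+\infty$, Stirling's formula gives
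\begin{equation}\label{eq:stirling}
\Delta(\sigma+it)=c_0\,t^{d(1/2-\sigma)}e^{-i\psi(t)}\bigl(1+O(1/t)\bigr),\qquad \psi(t)=dt\log t+c_1t+c_2\log t,
\end{equation}
with real $c_1,c_2$.

Measures are complex measures on $(0,\infty)$, and $|v|$ is the total variation of $v$. The unit mass at $x$ is denoted $[x]$. A function $r$ is identified with the measure $r(x)\,dx$.

\section{Mean values along a progression}
Fix $F\in\Sel$ of degree $d>0$, a number $\tau>0$ and a point $s_0$ whose real part $\beta$ lies in $[\frac12,1]$. Put $s_k=s_0+ik\tau$ and $q=e^{2\pi/\tau}$. Choose a smooth function $g$ with compact support in $(1,2)$ and integral one. For $y>0$ let
\[
S_K(y)=\frac1K\sum_k g(k/K)\,F(s_k)\,y^{ik\tau}.
\]

\begin{proposition}\label{prop:mean}
Suppose that one of the following conditions holds:
\begin{enumerate}
\item[a)] $\beta>\frac{d-1}{d+1}$,
\item[b)] $\sum_{n\le x}a(n)=O(x^{\beta'})$ for some $\beta'<\beta$.
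\end{enumerate}
Then $S_K(y)\to\sum_{n\in yq^{\IZ}}a(n)n^{-s_0}$ as $K\to\infty$.
\end{proposition}
\begin{proof}
By Poisson summation,
\[
U_K(x):=\frac1K\sum_kg(k/K)(y/x)^{ik\tau}=\sum_{j\in\IZ}\hat g\Bigl(K\Bigl(j+\frac{\log(x/y)}{\log q}\Bigr)\Bigr).
\]
For fixed $n$, the value $U_K(n)$ tends to $1$ if $n\in yq^\IZ$ and to $0$ otherwise. Uniformly in $K,M\ge1$, the function $U_K$ is bounded, its variation on $[M,2M]$ is bounded, and $\sum_{M\le n\le2M}|U_K(n)|\ll1+M/K$.

In case b) we have $S_K(y)=\sum a(n)n^{-s_0}U_K(n)$. By partial summation the terms with $M\le n<2M$ contribute $O(M^{\beta'-\beta})$, uniformly in $K$. So we may pass to the limit termwise.

In case a) choose $A>0$ with $A\beta>\frac{d-1}2$ and $A(1-\beta)<1$, and put $N=K^A$. Let $V(x)=\frac1{2\pi i}\int_{(2)}x^{-z}e^{z^2}\frac{dz}z$. This function is bounded, tends to $1$ at $0$ and decays rapidly at infinity. For small $\epsilon>0$ and $K\le k\le2K$, moving the contour gives
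\[
\sum_na(n)n^{-s_k}V(n/N)=F(s_k)+\frac1{2\pi i}\int_{(-\beta-\epsilon)}F(s_k+z)N^ze^{z^2}\frac{dz}z+O(1/K),
\]
where the error term accounts for a possible pole of $F$. We average this identity with the weights $K^{-1}g(k/K)y^{ik\tau}$.

The left side becomes $\sum a(n)n^{-s_0}V(n/N)U_K(n)$. For any fixed $M_1$, its terms with $n\ge M_1$ contribute $O(M_1^{\epsilon-\beta}+N^{1-\beta+\epsilon}/K)$. If $\epsilon$ is small, it therefore tends to the asserted limit.

In the integral we may assume $|\Im(z)|\le K^{1/2}$. Insert the absolutely convergent expansion $F(s)=\Delta(s)\sum\overline{a(n)}n^{s-1}$. In \eqref{eq:stirling} we have $\psi''(t)\asymp1/t$. So van der Corput's second derivative test \cite[Thm.\,5.9]{Ti} and partial summation give
\[
\sum_kg(k/K)\Delta(s_k+z)(ny)^{ik\tau}\ll K^{d(1/2+\epsilon)+1/2},
\]
uniformly in $n$ and $z$. The average of the integral is thus $O(K^{(d-1)/2+d\epsilon}N^{-\beta})$, which tends to zero for small $\epsilon$.
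\end{proof}

\begin{theorem}\label{thm:upper}
Under condition a) or b), we have $F(s_k)\ne0$ for infinitely many $k\ge1$.
\end{theorem}
\begin{proof}
Otherwise $\sum_{n\in yq^\IZ}a(n)n^{-s_0}=0$ for every $y>0$. The group $q^\IZ\cap\IQ^\times$ is cyclic, possibly trivial. Let $P$ be the finite set of primes occurring in a generator. The positive integers with all prime factors in $P$ form a disjoint union of sets $yq^\IZ\cap\IZ$. Summing over these sets gives $\prod_{p\in P}F_p(s_0)=0$. This is impossible for $\beta\ge\frac12$.
\end{proof}

There are no zeros with $\Re(s)>1$. Together with the symmetry of the zeros, the theorem therefore proves \eqref{eq:strip}.

\section{Balanced measures}
From now on $d>3$. Put $\lambda=d/2$ and $m=\lceil\frac{d-1}2\rceil$. Fix $\rho$ with $0<\rho<\frac{d-1}2$, and put $\eta=\frac{d-1}2-\rho$. A measure on a bounded interval is called balanced if it annihilates all polynomials of degree less than $m$. Define
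\[
\cB(z)=\frac1\lambda\sum_{j\ge0}\frac{(-1)^jz^{j/\lambda}}{j!\,\Gamma(j+\lambda)}=\frac1\lambda\,z^{(1-\lambda)/d}J_{\lambda-1}(2z^{1/d})\qquad(z>0).
\]
The power series and the asymptotics of the Bessel function \cite[\S7.21]{Wa} show that
\begin{equation}\label{eq:bessel}
z^l\cB^{(l)}(z)\ll_l\max(1,z^{1/d})^{\,l-(d-1)/2}\qquad(l\ge0).
\end{equation}
For $Q\ge1$, $y>0$ and a finite measure $v$ put
\[
f_y(x)=\exp\bigl(-y(x/Q)^{1/\lambda}\bigr),\qquad \cW v(x)=\frac1Q\int\cB(xx'/Q^2)\,d\bar v(x').
\]

\begin{lemma}\label{lem:theta}
For every finite measure $v$ we have $\int_0^\infty f_y(x)\,\cW v(x)\,dx=y^{-\lambda}\int f_{1/y}\,d\bar v$.
\end{lemma}
\begin{proof}
Since $\cB$ is bounded, Fubini's theorem reduces this to $v=[x']$. Integrate the series for $\cB$ termwise, using $\frac1Q\int_0^\infty f_y(x)(x/Q)^{j/\lambda}dx=\lambda\,\Gamma(j+\lambda)y^{-j-\lambda}$.
\end{proof}

\begin{lemma}\label{lem:dual}
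Let $v$ be balanced on an interval of length $H$ in $[X,2X]$, where $X\ge1$, and let $\|v\|$ be the total mass of $|v|$. Then
\[
\cW v(x)\ll Q^{-1/d}(1+x)^{-\eta/d}\,\|v\|\,(H/X)^\rho .
\]
For an arbitrary finite measure $v$, the same holds with $\int\max(1,x'^{-\eta/d})\,d|v|(x')$ in place of $\|v\|(H/X)^\rho$. The implied constants depend only on $d$.
\end{lemma}
\begin{proof}
Let $T=\max(1,(xX/Q^2)^{1/d})$. We may estimate the kernel directly, or subtract its Taylor polynomial of degree $m-1$ first. As $\rho\le m$, the bound \eqref{eq:bessel} gives
\[
Q\,\cW v(x)\ll\|v\|\,T^{-(d-1)/2}\min\bigl(1,(TH/X)^m\bigr)\le\|v\|(H/X)^\rho\,T^{-\eta}.
\]
Now use $T^{-\eta}\ll Q^{2\eta/d}(1+x)^{-\eta/d}$ and $2\eta<d-1$. The second assertion follows in the same way from $\cB(z)\ll\min(1,z^{-\eta/d})$.
\end{proof}

\begin{lemma}\label{lem:match}
Let $\nu$ be a finite measure on an interval $I\subseteq[X,2X]$ of length $H$.
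\begin{enumerate}
\item[i)] There is a polynomial $\sigma$ of degree less than $m$ such that $\nu-\sigma$ is balanced on $I$ and $\sigma\ll|\nu|(I)/H$ on $I$.
\item[ii)] Assume Hypothesis~\ref{hyp}, and let $X$ and $H/X^\vartheta$ be sufficiently large. Then there are numbers $b(p)\ll|\nu|(I)\log X/H$, indexed by the primes $p\in I$, such that $\sum b(p)[p]-\nu$ is balanced on $I$.
\end{enumerate}
In both cases the solution is a fixed linear function of the first $m$ moments of $\nu$.
\end{lemma}
\begin{proof}
Rescale $I$ to the unit interval. For i), expand in Legendre polynomials. For ii), cut $I$ into $2m-1$ equal parts and keep the first, the third, and so on. Each of these $m$ parts contains $\gg H/\log X$ primes. Let $\nu_1,\dots,\nu_m$ be the uniform probability measures on these sets of primes. The entries of the moment matrix $(\int t^l\,d\nu_i)$, $0\le l<m$, are bounded by one. Its determinant is
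\[
\int\prod_{i<j}(t_j-t_i)\,d\nu_1(t_1)\cdots d\nu_m(t_m)\ \ge\ (2m-1)^{-m(m-1)/2}.
\]
So some combination $\sum x_i\nu_i$ with $x_i\ll|\nu|(I)$ has the same first $m$ moments as $\nu$.
\end{proof}

\section{Construction of the Euler product}
Assume Hypothesis~\ref{hyp} and $d>1+2/(1-\vartheta)$. Let $s_0$ lie in the interior of the strip \eqref{eq:strip}, and now put $\beta=\max(\Re(s_0),1-\Re(s_0))$. Our assumptions say precisely that there is a $\kappa$ with
\[
\frac2{d-1}<\kappa<\min\Bigl(1-\vartheta,\frac{1-\beta}\beta\Bigr).
\]
We take the number $\rho$ of the previous section so that $\kappa\rho>1$, and we define positive numbers
\[
\gamma=1-\beta-\beta\kappa,\qquad c=\frac{1-\kappa}2,\qquad\delta=\min\Bigl(\frac\eta{2d},\frac{\gamma c}6\Bigr).
\]
Let $\omega(x)=(x+2)^{-\delta}\log^{-2}(x+2)$. Three more parameters $\varepsilon\le\frac12$, $q\ge2$ and $Q\ge1$ will be chosen later, in this order. Implied constants do not depend on them.

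For $j\ge0$, $Y=q^j$ and $M=1,2,4,\dots$, cut $[YM,2YM)$ into $\lceil(Y^\beta M)^\kappa\rceil$ equal half-open intervals. We call these the cells of level $j$. Since $1-\kappa>\vartheta$, there is a power of two $M_0\ge8$ such that Lemma~\ref{lem:match}\,ii) applies to all cells of level $0$ in $[M_0,\infty)$.

Let $B$ be the set of sequences $b=(b(p))_p$, indexed by the primes, such that
\[
b(p)=0\quad\text{for }p<M_0,\qquad |b(p)|\le\varepsilon\,p^{-\delta}/\log p\quad\text{for }p\ge M_0.
\]
For $b\in B$ let $a$ be the completely multiplicative function with $a(p)=b(p)$. A product of numbers $\ge2$ is at least their sum, so
\begin{equation}\label{eq:point}
|a(n)|\le\varepsilon\,n^{-\delta}/\log n\qquad(n>1).
\end{equation}

\begin{lemma}\label{lem:local}
Let $b\in B$, and let $J\subseteq[M,2M]$ be an interval of length $h\ge M^c/2$. Then
\[
\sum_{p\in J}|a(p)|\ll\varepsilon\,h\,\omega(M),\qquad\sum_{n\in J\ \mathrm{composite}}|a(n)|\ll\varepsilon^2h\,\omega(M).
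\]
\end{lemma}
\begin{proof}
The first bound follows from the Brun--Titchmarsh inequality. Write a composite $n\in J$ as $n_0p$, where $p$ is its largest prime factor. For fixed $n_0\le M^{c/2}$, the same inequality bounds the sum over $p$ by $O(\varepsilon h\omega(M)|a(n_0)|n_0^{\delta-1})$. Moreover,
\[
\sum_{n_0>1}|a(n_0)|n_0^{\delta-1}\le\prod_p\Bigl(1-\frac\varepsilon{p\log p}\Bigr)^{-1}-1\ll\varepsilon .
\]
If $n_0>M^{c/2}$, then $n$ is a product of two factors $\ge M^{c/2}$. Indeed, if $p\ge M^{1/4}$ we take $n_0$ and $p$. Otherwise $n$ has a divisor in $[M^{1/4},M^{1/2}]$. Applying \eqref{eq:point} to both factors gives $a(n)\ll\varepsilon^2\omega(M)$, and there are $O(h)$ such $n$.
\end{proof}

\subsection{The factor with prescribed poles}
Put
\[
E(s)=(1-q^{s_0-s})(1-q^{1-\bar s_0-s}),\qquad E(s)^{-1}=\sum_{j\ge0}e_jq^{-js}.
\]
Then $e_0=1$ and $|e_j|\le(j+1)q^{j\beta}$. For $b\in B$ define the measures
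\[
u_j=\sum_{n\ge1}a(n)[q^jn],\qquad u=\sum_{j\ge0}e_ju_j .
\]
For $j\ge1$ apply Lemma~\ref{lem:match}\,i) to $u_j$ on every cell of level $j$. This gives a piecewise polynomial function $\sigma_j$, supported in $[q^j,\infty)$, such that $u_j-\sigma_j$ is balanced on each of these cells. Let $\sigma=\sum_{j\ge1}e_j\sigma_j$. The sums for $u$ and $\sigma$ are locally finite.

\begin{lemma}\label{lem:spikes}
For all $b\in B$ and $x>0$ we have $\sigma(x)\ll q^{-\gamma/2}\omega(x)$.
\end{lemma}
\begin{proof}
Let $j\ge1$ and $Y=q^j$. Let $x$ lie in the cell $YJ\subseteq[YM,2YM)$ of level $j$. The length $h$ of $J$ is at least $\frac12M^{1-\kappa}Y^{-\beta\kappa}$, and
\[
e_j\sigma_j(x)\ll(j+1)\,Y^{\beta-1}\,\frac1h\sum_{n\in J}|a(n)| .
\]
Suppose first that $Y\le M^c$. Then $M>1$ and $h\ge M^c/2$, so Lemma~\ref{lem:local} applies. Since $\omega(M)\ll Y^\delta\omega(x)$, we get the bound $(j+1)Y^{\beta-1+\delta}\omega(x)$.

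Suppose next that $Y>M^c$. Using only $|a(n)|\le1$, we get the bound
\[
(j+1)Y^{\beta-1}(1+1/h)\ll(j+1)Y^{-\gamma}.
\]
Here $x\le2Y^{3/(2c)}$, so that $Y^{-\gamma/2}\ll x^{-2\delta}\ll\omega(x)$.

In both cases $e_j\sigma_j(x)\ll(j+1)q^{-j\gamma/2}\omega(x)$. It remains to sum over $j\ge1$.
\end{proof}

\begin{proposition}\label{prop:fix}
If $q$ is large enough, and $Q$ is large enough in terms of $q$, then there is a $b\in B$ such that $\Theta(y)=\int f_y\,du$ satisfies
\begin{equation}\label{eq:modular}
\Theta(1/y)=y^\lambda\,\overline{\Theta(y)}\qquad(y>0).
\end{equation}
\end{proposition}
\begin{proof}
Let $R$ be the set of $r\in L^\infty(0,\infty)$ with $|r|\le\varepsilon^2\omega$ almost everywhere. We define a map $(b,r)\mapsto(b',r')$ from $B\times R$ to itself.

Given $(b,r)$, form $a$, $u_j$, $\sigma_j$ and $\sigma$ from $b$, and put
\[
\nu=r-\sigma-\sum_{n\ \mathrm{composite}}a(n)[n].
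\]
Suppose $q^{-\gamma/2}\le\varepsilon^2$. By Lemmas~\ref{lem:local} and \ref{lem:spikes}, a cell $I\subseteq[M,2M)$ of level $0$ and length $H$ satisfies $|\nu|(I)\ll\varepsilon^2H\omega(M)$. Define $b'$ by Lemma~\ref{lem:match}\,ii) on the cells of level $0$ in $[M_0,\infty)$, and put $b'(p)=0$ for $p<M_0$. Then $b'(p)\ll\varepsilon^2p^{-\delta}/\log p$. We fix $\varepsilon$ so small that this forces $b'\in B$. Then we fix any $q\ge\max(2,\varepsilon^{-4/\gamma})$.

Now put
\[
v=v_0+\sum_{j\ge1}e_j(u_j-\sigma_j),\qquad v_0=[1]+\sum_pb'(p)[p]-\nu .
\]
We split $v$ into pieces. The first piece is the restriction of $v_0$ to $(0,M_0)$, which is $[1]$ plus a bounded density. The other pieces are the restrictions of $v_0$ to the cells of level $0$ in $[M_0,\infty)$, and those of $e_j(u_j-\sigma_j)$ to the cells of level $j$. All these other pieces are balanced. Those of level $j$ in $[YM,2YM)$ have total mass $O((j+1)Y^\beta M)$, and their cells have relative length at most $(Y^\beta M)^{-\kappa}$.

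Let $r'$ be the sum of the transforms under $\cW$ of all the pieces. By Lemma~\ref{lem:dual} this sum converges absolutely, and
\[
r'(x)\ll Q^{-1/d}(1+x)^{-\eta/d}\Bigl(1+\sum_{j\ge0}\sum_M(j+1)(q^{j\beta}M)^{1-\kappa\rho}\Bigr).
\]
The double sum is finite, because $\kappa\rho>1$ and $M$ runs over the powers of two. Since $\delta<\eta/d$, we have $r'\in R$ for all $(b,r)$ once $Q$ is large enough.

Give $B$ the product topology and $R$ the weak-$*$ topology. Then $B\times R$ is convex, compact and metrizable. Along a convergent sequence in $B\times R$, each $a(n)$ converges, and so does each moment of $\nu$ on each cell. Hence each $b'(p)$ converges. For fixed $x$ the transform of each piece converges as well. Our bounds are uniform on $B\times R$, so $r'$ converges pointwise and boundedly, hence in the weak-$*$ topology. Thus the map is continuous, and by the Schauder--Tychonoff theorem it has a fixed point $(b,r)$.

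At the fixed point $v_0=u_0+\sigma-r$, and therefore $u=v+r$. Put $\Theta_v(y)=\int f_y\,dv$. Apply Lemma~\ref{lem:theta} to each piece and sum. This is permitted, since the series for $r'=r$ is dominated by a bounded function and the masses of the pieces grow only polynomially. We obtain
\[
\Theta(y)=\Theta_v(y)+y^{-\lambda}\,\overline{\Theta_v(1/y)},
\]
and this implies \eqref{eq:modular}.
\end{proof}

\begin{theorem}\label{thm:exist}
Assume Hypothesis~\ref{hyp} and $d>1+2/(1-\vartheta)$. Let $\tau>0$ and $\frac2{d+1}<\Re(s_0)<\frac{d-1}{d+1}$. Then there is an entire function $F\in\Sel$ of degree $d$ with
\[
F(s_0+ik\tau)=0\qquad\text{for all }k\in\IZ .
\]
Its coefficients are completely multiplicative and bounded by one.
\end{theorem}
\begin{proof}
Take $q=e^{2\pi l/\tau}$ with a large integer $l$, and take $Q$ and $b$ as in Prop.\,\ref{prop:fix}. Put
\[
F(s)=\sum_na(n)n^{-s}=\prod_p(1-b(p)p^{-s})^{-1}.
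\]
Axioms i) and iv) hold because $|b(p)|\le1$. For $\Re(s)>1$ we have $\int x^{-s}du=F(s)/E(s)$. So \eqref{eq:modular} gives
\[
\Lambda(s):=Q^s\Gamma(\lambda s)\frac{F(s)}{E(s)}=\int_0^\infty\Theta(y)y^{\lambda s}\frac{dy}y=\int_1^\infty\bigl(\Theta(y)y^{\lambda s}+\overline{\Theta(y)}y^{\lambda(1-s)}\bigr)\frac{dy}y .
\]
As $u$ is supported in $[1,\infty)$, the function $\Theta$ decays exponentially at infinity. Hence $\Lambda$ is entire of finite order and $\Lambda(s)=\Lambda^*(1-s)$.

It follows that $F(s)=E(s)\Lambda(s)Q^{-s}/\Gamma(\lambda s)$ is entire of finite order and vanishes at every zero of $E$. These zeros include the points $s_0+ik\tau$. Finally, $E^*(1-s)=q^{2s-1}q^{\bar s_0-s_0}E(s)$. Therefore
\[
\Phi(s)=(qQ)^s\Gamma(\lambda s)F(s)=q^sE(s)\Lambda(s)
\]
satisfies $\Phi(s)=q^{s_0-\bar s_0}\,\Phi^*(1-s)$. This is axiom iii), with degree $2\lambda=d$.
\end{proof}

\section{Sharp exponents}\label{sec:cons}
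The theorem of Baker, Harman and Pintz allows $\vartheta=0.525$, and then $1+2/(1-\vartheta)=99/19$. So the results of this section are unconditional. If Hypothesis~\ref{hyp} holds for every $\vartheta>0$, then $99/19$ may be replaced by $3$ throughout.

\begin{theorem}[Progressions of zeros]\label{thm:main}
Let $d>99/19$ and $\tau>0$, and suppose that $\Re(s_0)$ is different from $\frac2{d+1}$ and $\frac{d-1}{d+1}$. The following assertions are equivalent:
\begin{enumerate}
\item[i)] some $F\in\Sel$ of degree $d$ vanishes at $s_0+ik\tau$ for all $k\in\IZ$,
\item[ii)] some $F\in\Sel$ of degree $d$ vanishes at $s_0+ik\tau$ for all large $k$,
\item[iii)] $\frac2{d+1}<\Re(s_0)<\frac{d-1}{d+1}$.
\end{enumerate}
For $0<d<3$, assertion ii) is false for all $s_0$ and $\tau$.
\end{theorem}
\begin{proof}
Combine \eqref{eq:strip} with Thm.\,\ref{thm:exist}. For $d<3$ the strip \eqref{eq:strip} is empty.
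\end{proof}

For entire $F$, Landau's method bounds $\sum_{n\le x}a(n)$ by $O(x^{(d-1)/(d+1)+\epsilon})$. For automorphic $L$-functions the exponent $\frac{d-1}{2d}$ is expected, see \cite{FI}. The axioms alone give nothing better than Landau's exponent.

\begin{theorem}[Sums of coefficients]
For $d>99/19$ and $\beta'<\frac{d-1}{d+1}$ there is an entire $F\in\Sel$ of degree $d$, with $|a(n)|\le1$, such that $\sum_{n\le x}a(n)$ is not $O(x^{\beta'})$.
\end{theorem}
\begin{proof}
Apply Thm.\,\ref{thm:exist} with $\max(\beta',\frac12)<s_0<\frac{d-1}{d+1}$. By Thm.\,\ref{thm:upper}, condition b) of Prop.\,\ref{prop:mean} cannot hold.
\end{proof}

The functions of Thm.\,\ref{thm:exist} also bear on the conjectures for $\Sel$ listed in \cite{KP}. For $\Re(s_0)\ne\frac12$ they violate the Riemann hypothesis for this class, and for $d\notin\IZ$ they violate the degree conjecture. By \eqref{eq:point} the sum $\sum|a(p)|^2/p$ converges, whereas Selberg's orthonormality conjecture implies divergence for every $F\ne1$. Any proof that automorphic $L$-functions of degree at least six have no vertical progression of zeros must therefore use more than the four axioms.

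\begin{footnotesize}
\begin{thebibliography}{KNS}
\bibitem[BHP]{BHP} R.~C. Baker, G. Harman, J. Pintz, \emph{The difference between consecutive primes, II}, Proc. London Math. Soc. 83 (2001), 532--562.
\bibitem[BR]{BR} I. Bochkov, R. Romanov, \emph{On zeroes and poles of Helson zeta functions}, J. Funct. Anal. 282 (2022).
\bibitem[FI]{FI} J.~B. Friedlander, H. Iwaniec, \emph{Summation formulae for coefficients of $L$-functions}, Canad. J. Math. 57 (2005), 494--505.
\bibitem[KP]{KP} J. Kaczorowski, A. Perelli, \emph{The Selberg class: a survey}, in: Number Theory in Progress, de Gruyter, 1999, 953--992.
\bibitem[KNS]{KNS} A. Kulikov, F. Nazarov, M. Sodin, \emph{Fourier uniqueness and non-uniqueness pairs}, J. Math. Phys. Anal. Geom. 21 (2025).
\bibitem[LvF]{LvF} M.~L. Lapidus, M. van Frankenhuijsen, \emph{Fractal Geometry, Complex Dimensions and Zeta Functions}, 2nd ed., Springer, 2013.
\bibitem[LR]{LR} X. Li, M. Radziwi\l\l, \emph{The Riemann zeta function on vertical arithmetic progressions}, Int. Math. Res. Not. (2015), 325--354.
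\bibitem[LRS]{LRS} W. Luo, Z. Rudnick, P. Sarnak, \emph{On Selberg's eigenvalue conjecture}, Geom. Funct. Anal. 5 (1995), 387--401.
\bibitem[MN]{MN} G. Martin, N. Ng, \emph{Nonzero values of Dirichlet $L$-functions in vertical arithmetic progressions}, Int. J. Number Theory 9 (2013), 813--843.
\bibitem[Pu]{Pu} C.~R. Putnam, \emph{On the non-periodicity of the zeros of the Riemann zeta-function}, Amer. J. Math. 76 (1954), 97--99.
\bibitem[RW]{RW} M. R\"osner, R. Weissauer, \emph{Multiplicity one for certain paramodular forms of genus two}, arXiv preprint, 2016.
\bibitem[Sei]{Seip} K. Seip, \emph{Universality and distribution of zeros and poles of some zeta functions}, J. Anal. Math. 141 (2020), 331--381.
\bibitem[Sel]{Sel} A. Selberg, \emph{Old and new conjectures and results about a class of Dirichlet series}, Proc. Amalfi Conf. Analytic Number Theory (Maiori, 1989), Univ. Salerno, 1992, 367--385.
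\bibitem[Ti]{Ti} E.~C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., Oxford, 1986.
\bibitem[Wa]{Wa} G.~N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge, 1944.
\end{thebibliography}
\end{footnotesize}
\end{document}
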